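\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PBr}{PBr}
\DeclareMathOperator{\Sim}{Sim}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}
\def\D{\mathcal{D}}\def\T{\mathcal{T}}\def\A{\mathcal{A}}\def\B{\mathcal{B}}
\def\G{\mathcal{G}}\def\H{\mathcal{H}}\def\V{\mathcal{V}}\def\O{\mathcal{O}}
\def\sli{\mathcal{P}}\def\h{\mathfrak{h}}\def\reg{\mathrm{reg}}
\def\Eu{\mathrm{Eu}}\def\bi{\mathbf{i}}\def\Se{\mathbb{S}}\def\Du{\mathbb{D}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

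\title[Stability conditions for Dynkin quivers and period maps]
{Stability conditions on $\mathrm{CY}_N$ categories associated to Dynkin quivers and period maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a quiver of type $A$, $D$ or $E$ and let $N\ge3$. We prove that the space of stability conditions on the $N$-Calabi-Yau category of $Q$ is biholomorphic to the universal cover of the regular orbit space $\h_{\reg}/W$, and that central charges are periods of Milnor fibers of the corresponding simple singularity. Letting $N$ tend to infinity, we prove that the space of stability conditions on $D^b(\C Q)$ is biholomorphic to $\h/W$, with central charges given by oscillatory integrals. This extends theorems of Ikeda and of Haiden-Katzarkov-Kontsevich from type $A$ to all simply laced Dynkin types.
\end{abstract}

\maketitle

\section{Introduction}
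Bridgeland \cite{Br1} attached to a triangulated category $\D$ a complex manifold $\Stab(\D)$ of stability conditions, on which central charges are local coordinates. Ikeda \cite{I} computed this manifold for the $N$-Calabi-Yau ($\mathrm{CY}_N$) category of an $A_n$-quiver. It is the universal cover of a space of polynomials with distinct roots, and central charges are periods.

In this paper, we extend that theorem to every quiver $Q$ of type $A_n$, $D_n$ or $E_n$. We treat both the finite dimensional derived category $\D_Q^N$ of the Ginzburg $\mathrm{CY}_N$ dg algebra and the category $\D_Q^\infty:=D^b(\C Q)$. The proof in type $A$ rests on trajectories of quadratic differentials, for which no substitute is known in type $E$. We instead recover the Cartan subalgebra from the category, as a metric completion. The argument is the same in all types.

\subsection{Background geometry}
Let $\h$ be the Cartan subalgebra and $W$ the Weyl group of $Q$. The space $M:=\h/W$ is the base of the weighted homogeneous miniversal unfolding $F(\xi,t)$, with $\xi\in\C^3$ and $t\in M$, of the Kleinian singularity of type $Q$. The complement of the discriminant is $M_{\reg}=\h_{\reg}/W$, and its fundamental group is the Artin group $\Br$. For $t\in M_{\reg}$, the Milnor fiber
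\[
\mathcal{X}^N_t:=\{F(\xi,t)=y_1^2+\dots+y_{N-2}^2\}\subset\C^{N+1}
\]
is smooth and carries the residue $N$-form $\Omega_t$. Over the universal cover $\widetilde{M}_{\reg}$, the groups $H_N(\mathcal{X}^N_t;\Z)$ form a constant lattice $\Lambda_N$ of rank $n$. This gives the period map
\[
\mathcal{W}_N\colon\widetilde{M}_{\reg}\to\Hom(\Lambda_N,\C),\qquad
\mathcal{W}_N(t)(\gamma)=\int_\gamma\Omega_t .
\]
Similarly, the Lefschetz thimbles of $F(\cdot,t)$ along which $\Re F\to-\infty$ span a constant lattice $\Lambda_\infty$ of rank $n$ over $M$, and we put
\[
\mathcal{W}_\infty\colon M\to\Hom(\Lambda_\infty,\C),\qquad
\mathcal{W}_\infty(t)(\gamma)=\int_\gamma e^{F(\xi,t)}d\xi .
\]

\subsection{Summary of results}
Write $\mathcal{Z}\colon\Stab(\D)\to\Hom(K(\D),\C)$ for the central charge map. The group $\Br$ acts on $\D^N_Q$ by spherical twists, and $\C$ acts on every space of stability conditions. Let $h$ be the Coxeter number and $d:=(N-2)h+2$. We let $a\in\C$ act on $\widetilde{M}_{\reg}$ by lifting the flow $x\mapsto e^{-2\pi\bi a/d}x$ of $\h$.

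\begin{thm}\label{main}
Let $Q$ be of type $A$, $D$ or $E$, and let $3\le N<\infty$. There are an isomorphism of lattices $K(\D^N_Q)\cong\Lambda_N$ and a biholomorphism
\[
K_N\colon\widetilde{M}_{\reg}\longrightarrow\Stab(\D^N_Q),
\]
equivariant for $\Br$ and for $\C$, such that $\mathcal{Z}\circ K_N=\mathcal{W}_N$. In particular, $\Stab(\D^N_Q)/\Br\cong\h_{\reg}/W$.
\end{thm}

\begin{thm}\label{main2}
Let $Q$ be of type $A$, $D$ or $E$. There are an isomorphism of lattices $K(\D^\infty_Q)\cong\Lambda_\infty$ and a biholomorphism
\[
K_\infty\colon\h/W\longrightarrow\Stab(\D^\infty_Q)
\]
such that $\mathcal{Z}\circ K_\infty=\mathcal{W}_\infty$. In particular, $\Stab(D^b(\C Q))\cong\C^n$.
\end{thm}

Both isomorphisms are formulated as expectations in \cite[Section 1.2]{IQ1}, where the underlying conjecture is attributed to Takahashi. The analogue of Theorem \ref{main} for $N=2$ is known in all types \cite{T,Br2,BT}. Theorem \ref{main} in type $A$ is the main theorem of \cite{I}, and Ikeda and Qiu \cite{IQ2} extended it, still in type $A$, to complex $N$. Theorem \ref{main2} in type $A$ is due to Haiden, Katzarkov and Kontsevich \cite{HKK}. Both theorems for $A_2$ are in \cite{BQS}. In type $D$, descriptions by quadratic differentials were given by Bridgeland and Smith \cite{BS} for $N=3$, and by Lu, Qiu and Wu \cite{LQW} for $N=\infty$ through skew-gentle algebras.

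For general Dynkin quivers the homotopy type was known: these spaces are contractible, by Qiu-Woolf \cite{QW} and Adachi-Mizuno-Yang \cite{AMY}. We use their results, but none of the special cases above. To our knowledge, the complex structure had not been determined in type $E$ for any $3\le N\le\infty$, nor in type $D$ for $4\le N<\infty$. We do not treat the complex values of $N$ considered in \cite{IQ1,IQ2}.

\subsection{Basic ideas}
Let $X$ be the quotient of $\Stab(\D^N_Q)$ by the pure braid group. We complete $X$ in a metric which allows objects to become massless. The massless objects at a boundary point form the category of a smaller quiver. By induction on $n$, the completion minus one point is then a complex manifold, whose boundary looks locally like a reflection arrangement. Its quotient $P$ by $\C^*$ is compact. The volume form given by central charges computes the canonical class of $P$, and this forces $P\cong\P^{n-1}$. A residue calculation identifies central charges with periods. For $N=\infty$, we prove an a priori estimate which lets us pass to the limit in the isomorphisms $K_N$.

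Partial compactifications by massless objects were introduced in \cite{Bo,BPPW}, and a smooth compactification for $A_n$ and $N=3$ was obtained from quadratic differentials in \cite{BMS}. Hearts of quotient categories are used as in \cite{BMQS}. Lemma \ref{projective} is a variant, without a K\"ahler hypothesis, of the characterization of projective spaces in \cite{KO}. The view of $\D^\infty_Q$ as a limit of the $\D^N_Q$ comes from \cite{Q,BQS}.

\subsection*{Notations}
We work over $\C$ and put $\bi=\sqrt{-1}$ and $\nu:=(N-2)/2$, so that $d/2=1+\nu h$. The vertices of $Q$ are $1,\dots,n$, and $Q_J$ is the full subquiver on a subset $J$. For the induction we allow disjoint unions of Dynkin quivers, but $Q$ is connected whenever $h$ occurs. A heart is the heart of a bounded t-structure. The letter $C$ denotes positive constants.

\section{Period maps associated to root systems}
\subsection{Braid groups}\label{sec_braid}
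Let $\Delta_+$ be the set of positive roots, $\alpha_1,\dots,\alpha_n$ the simple roots, and $r_\alpha\in W$ the reflection in $\alpha$. We recall some standard facts \cite{Bk,De}. In $\Br=\pi_1(M_{\reg})$, the $i$-th generator is represented by a path which starts in the real fundamental chamber and makes a positive half-turn around the $i$-th wall. The group $\Br$ is torsion free. The pure braid group $\PBr=\ker(\Br\to W)=\pi_1(\h_{\reg})$ has abelianization $\bigoplus_{\alpha\in\Delta_+}\Z e_\alpha$, where $e_\alpha$ is a positive loop around the mirror of $\alpha$. If $c$ is the product of the generators in any order, then $c^h$ is pure and has class $\sum_\alpha e_\alpha$.

A subscript $J$ refers to $Q_J$. Filling in the mirrors of the roots outside the span of $J$ gives a retraction $\PBr\to\PBr_J$.

\subsection{Twisted periods}
For tangent vectors $u,v$ at $x\in\h_{\reg}$, put
\[
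u\star v:=\sum_{\alpha\in\Delta_+}\frac{\alpha(u)\alpha(v)}{\alpha(x)}\,\alpha^\vee .
\]
Note that $x\star v=hv$.

\begin{defi}
A twisted period is a local holomorphic function $p$ on $\h_{\reg}$, homogeneous of degree $d/2$, such that $\partial_u\partial_vp=\nu\,dp(u\star v)$ for all $u,v\in\h$.
\end{defi}

A twisted period is determined by its differential at one point. The equation says that $dp$ is flat for a connection $\nabla^\nu$ on the cotangent bundle, the Dunkl connection of \cite{CHL}. This connection is invariant under $W$ and $\C^*$. Along the mirror of $\alpha$, it has a logarithmic pole with residue $-\nu(1-r_\alpha)$.

\subsection{Unfoldings}
Let $t^1,\dots,t^n$ be Saito's flat coordinates on $M$, with $\partial F/\partial t^1=1$. They are invariant polynomials of degrees $hq_i$, where $q_1=1$ and $0<q_i<1$ for $i>1$. The map $\partial_i\mapsto\partial F/\partial t^i$ identifies $T_tM$ with the Jacobi ring of $F(\cdot,t)$. This gives a product $\circ$ with unit $e=\partial_1$, which does not depend on $t^1$. The Euler field $\Eu=\sum q_it^i\partial_i$ corresponds to the class of $F$. We use the following known results.

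\begin{prop}[\cite{Sa,Du,AGV,Lo}]\label{known}\leavevmode
\begin{itemize}
\item[(1)] The periods $\int_\gamma\Omega_t$ are twisted periods.
\item[(2)] Put $G\partial_k:=(\nu+1/h-q_k)\partial_k$. In flat coordinates, the twisted periods are the solutions of
\[
\partial_i\partial_jp=dp\bigl(G(\Eu^{-1}\circ\partial_i\circ\partial_j)\bigr),\qquad \Eu\,p=(\nu+1/h)p .
\]
\item[(3)] The oscillatory integrals over a basis of $\Lambda_\infty$ are linearly independent functions.
\item[(4)] All critical values of $F(\cdot,t)$ vanish only when $t=0$.
\end{itemize}
\end{prop}

Let $|t|$ be the largest absolute value of a critical value of $F(\cdot,t)$. By (4) and homogeneity, for every critical point $\xi$ of $F(\cdot,t)$ we have
\begin{equation}\label{size}
|t^i|\le C|t|^{q_i},\qquad |\partial F/\partial t^i(\xi,t)|\le C|t|^{1-q_i}.
\end{equation}

\section{$\mathrm{CY}_N$ categories associated to Dynkin quivers}
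Until Section \ref{sec_infty}, we fix $3\le N<\infty$ and write $\D=\D^N_Q$.

\subsection{Ginzburg dg algebras and hearts}
The Ginzburg dg algebra $\Gamma_NQ$ is the path algebra on the arrows $a$ of $Q$, reversed arrows $a^*$ of degree $2-N$, and a loop of degree $1-N$ at each vertex. The differential sends the sum of the loops to $\sum[a,a^*]$. The simple modules $R_1,\dots,R_n$ generate the standard heart $\H_0\subset\D$. They are spherical, and we write $\Phi_i=\Phi_{R_i}$ for their twists \cite{ST}. Recall that $\Phi_S(E)$ is the cone of $\Hom^\bullet(S,E)\otimes S\to E$, and that $\Phi_S(S)=S[1-N]$.

Restriction along $\Gamma_NQ\to\C Q$ gives an exact functor $L\colon\D^\infty_Q\to\D$. It identifies the Grothendieck groups, and by \cite[Lemma 4.4]{Ke},
\begin{equation}\label{imm}
\Hom^k(LE,LE')\cong\Hom^k(E,E')\oplus\Hom^{N-k}(E',E)^*,
\end{equation}
where $L$ is the inclusion of the first summand.

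Let $\D_J\subset\D$ be the thick subcategory generated by the $R_i$ with $i\in J$. Restriction along $\Gamma_NQ\to\Gamma_NQ_J$ is bijective on graded morphisms between simple modules. Hence it identifies $\D^N_{Q_J}$ with $\D_J$.

\begin{thm}[\cite{KQ,QW,AMY}]\label{hearts}\leavevmode
\begin{itemize}
\item[(1)] Every heart $\A$ of $\D$ has finite length and has $n$ simple objects, all spherical. Only finitely many hearts lie between $\A[-1]$ and $\A[1]$. Any two hearts are joined by a sequence of simple tilts.
\item[(2)] The twists $\Phi_i$ define a free action of $\Br$ on the set of hearts, with finitely many orbits. Each orbit contains a heart whose simple objects lie in the image of $L$.
\item[(3)] The space $\Stab(\D)$ is contractible.
\end{itemize}
Statements (1) and (3) also hold for $\D^\infty_Q$, with exceptional simple objects in place of spherical ones.
\end{thm}

The backward tilt of $\A$ at a torsion class $\G$ is the heart $\langle\G^\perp,\G[-1]\rangle$. If $\G$ is generated by a simple object $S$, the new simple objects are $S[-1]$ and the cones of
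\begin{equation}\label{tilt}
\Hom^1(S,S')\otimes S[-1]\to S',\qquad S'\in\Sim\A\setminus\{S\}.
\end{equation}
There is a dual formula for the inverse, forward tilt \cite[Proposition 5.4]{KQ}.

\begin{lem}\label{steps}
The backward tilt of $\A$ at $\G$ is reached from $\A$ by finitely many backward simple tilts at objects of $\G$.
\end{lem}
\begin{proof}
If $\G\ne0$, it contains a simple object $S$, since it is closed under quotients. After tilting at $S$, the required heart is the backward tilt at $\G\cap S^\perp$. We repeat this step. The process stops by Theorem \ref{hearts}(1).
\end{proof}

\subsection{Subcategories generated by simple objects}
Order the simple $\C Q$-modules into an exceptional sequence, and let $c\in\Br$ be the product of the $\Phi_i$ in this order. Let $\Se$ be the Serre functor of $\D^\infty_Q$. The following relation is familiar; for $A_2$, see \cite{BQS}.

\begin{lem}\label{coxeter}
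We have $c(LE)\cong L(\Se E)[1-N]$ for all $E\in\D^\infty_Q$. Hence $c^h(R_i)\cong R_i[-d]$.
\end{lem}
\begin{proof}
For an exceptional pair $(E,E')$, formula \eqref{imm} shows that $LE$ is spherical and that $\Phi_{LE}(LE')$ is the image under $L$ of the left mutation of $E'$ through $E$. Since $\Phi_S\Phi_{S'}=\Phi_{\Phi_S(S')}\Phi_S$, the product $\Phi_{LE_1}\cdots\Phi_{LE_n}$ attached to a full exceptional sequence is invariant under mutations and shifts. These operations are transitive \cite{CB}, so the product is always $c$.

Every indecomposable $E$ occurs as the last term $E_n$ of such a sequence. Its left mutation through all the other terms is $\Se E$ \cite{Bn}. This proves the first claim. The second follows from $\Se^h(E)\cong E[h-2]$.
\end{proof}

\begin{prop}\label{parabolic}
A thick subcategory $\T\subset\D$ generated by some simple objects of a heart has the form $b(\D_J)$ with $b\in\Br$.
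\end{prop}
\begin{proof}
By Theorem \ref{hearts}(2), it suffices to treat the subcategories generated by $L(\mathcal{C})$, where $\mathcal{C}\subset\D^\infty_Q$ is thick. We use induction on $n$, and may assume that $\mathcal{C}\ne\D^\infty_Q$. As $Q$ is Dynkin, $\mathcal{C}$ is generated by an exceptional sequence. So there is an indecomposable $E$ with $\Hom^\bullet(E,\mathcal{C})=0$. Some $\Se^kE$ is a shift of the projective module at a vertex $i$. Then $\Se^k\mathcal{C}\subset\D^\infty_{Q_I}$, where $I$ is the complement of $i$. By Lemma \ref{coxeter}, $c^k(\T)$ is generated by $L(\Se^k\mathcal{C})$. We conclude by the induction hypothesis in $\D_I$.
\end{proof}

\subsection{Faces}
Let $\T$ be generated by some simple objects of a heart $\A$. Then $\A\cap\T$ is a Serre subcategory of $\A$ and a heart of $\T$. The image $\overline{\A}$ of $\A$ is a heart of $\D/\T$, and the quotient functor is t-exact \cite[Proposition 2.20]{AGH}. We call $f=(\T,\overline{\A})$ a \emph{face}, and say that $\A$ \emph{refines} $f$. In view of Proposition \ref{parabolic}, we assume that $\T=\D_J$, and put $m=n-|J|$.

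\begin{lem}\label{face}
The map $\A\mapsto\A\cap\T$ is a $\Br_J$-equivariant bijection from the hearts refining $f$ to the hearts of $\T$. It commutes with simple tilts at objects of $\T$.
\end{lem}
\begin{proof}
Twists along objects of $\T$ do not change images in $\D/\T$, which gives equivariance. By \eqref{tilt}, a simple tilt of $\A$ at an object of $\T$ again refines $f$, and it induces the same tilt of $\A\cap\T$. Surjectivity follows from Theorem \ref{hearts}(1) for $\T$.

Suppose that $\A$ and $\A'$ refine $f$ and have the same intersection $\B$ with $\T$. Let $E\in\A$. Its truncation $\tau^{<0}E$ with respect to $\A'$ vanishes in $\D/\T$, so it is an extension of objects of $\B[k]$ with $k>0$. As $\B\subset\A$, the map $\tau^{<0}E\to E$ is zero, and so $\tau^{<0}E=0$. Dually $\tau^{>0}E=0$. Thus $\A\subset\A'$, and the hearts agree.
\end{proof}

Let $\A(\B)$ be the heart corresponding to a heart $\B$ of $\T$. Its simple objects outside $\T$ are indexed by the simple objects of $\overline{\A}$. We denote their classes by $c_1(\B),\dots,c_m(\B)\in K(\D)$. Then $c_j(b\B)=b\,c_j(\B)$ for $b\in\Br_J$. By \eqref{tilt} and Lemma \ref{steps}, if $\B'$ is the backward tilt of $\B$ at $\G$, then
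\begin{equation}\label{jump}
c_j(\B')-c_j(\B)\ \text{ is a sum of classes of objects of }\G .
\end{equation}

\begin{lem}\label{stabilizer}
The stabilizer of $f$ in $\PBr$ is $\PBr_J$.
\end{lem}
\begin{proof}
The stabilizer acts freely on the hearts refining $f$. Its subgroup $\PBr_J$ has finitely many orbits there by Lemma \ref{face}, so it has finite index. The retraction $\PBr\to\PBr_J$ therefore has finite kernel on the stabilizer. This kernel is trivial, since $\Br$ is torsion free.
\end{proof}

\section{Bridgeland stability conditions}
\subsection{Norms and group actions}
Put $V:=\Hom(K(\D),\C)$. We identify each tangent space of $\Stab(\D)$ with $V$. A stability condition $\sigma=(Z_\sigma,\sli)$ has heart $\sli(0,1]$. Those with a given heart $\A$ are parametrized by the charges of the simple objects, which range over $(\mathbb{H}\cup\R_{<0})^n$, where $\mathbb{H}$ is the open upper half-plane. For $a\in\C$, the stability condition $a\cdot\sigma$ has central charge $e^{-\pi\bi a}Z_\sigma$ and slicing $\sli(\phi+\Re a)$.

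\begin{lem}\label{near}
A stability condition $\sigma$ has only finitely many phases in $(0,1]$. The heart of any $\sigma'$ close to $\sigma$ is the backward tilt of the heart of $\sigma$ at a torsion class contained in $\sli(1)$.
\end{lem}
\begin{proof}
By Theorem \ref{hearts}(1), there are finitely many hearts $\sli(\theta,\theta+1]$ with $0\le\theta\le1$. This gives the first claim. It follows that $\sli(>0)\subset\sli'(>0)\subset\sli(\ge0)$ for $\sigma'$ close to $\sigma$, which is the second.
\end{proof}

If $\sigma$ has heart $\A$, we define a $\Br$-invariant norm on the tangent space by
\[
\norm{v}_\sigma:=\max_{S\in\Sim\A}|v(S)| .
\]
By Theorem \ref{hearts}, there is a single constant $C$ such that
\begin{equation}\label{compare}
C^{-1}\norm{\cdot}_\sigma\le\norm{\cdot}_{\sigma'}\le C\norm{\cdot}_\sigma
\end{equation}
whenever the heart of $\sigma'$ lies between $\A[-1]$ and $\A[1]$. This applies to all $\sigma'$ close to $\sigma$, and to $\theta\cdot\sigma$ for $\theta\in[-1,1]$.

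By Lemma \ref{near} and Theorem \ref{hearts}, $\Br$ acts freely and properly discontinuously on $\Stab(\D)$. We put
\[
X:=\Stab(\D)/\PBr
\]
and give this complex manifold the length metric of our norm. Let $\overline{X}$ be its completion, on which $W$ acts by isometries. We identify $H_1(X;\Z)$ with $\bigoplus\Z e_\alpha$ by giving a path from $\sigma$ to $b\sigma$ the class of $b$.

Let $Q$ be connected. By Lemma \ref{coxeter}, we have $c^h\sigma=(-d)\cdot\sigma$ when $\sigma$ has heart $\H_0$, and hence for all $\sigma$ by analytic continuation. So $\C^*$ acts on $X$, with $\lambda=e^{2\pi\bi u}$ acting as $\sigma\mapsto(-du)\cdot\sigma$. Central charges are homogeneous of degree $d/2$, and the orbits of the unit circle have class $\sum e_\alpha$. By \eqref{compare}, the action extends continuously to $\overline{X}$. A number $\lambda>0$ multiplies distances by $\lambda^{d/2}$. Therefore $\R_{>0}$ has a unique fixed point $o\in\overline{X}$, and $o$ is fixed by $\C^*$ and $W$.

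\subsection{Stability conditions near a face}
Let $f$ be a face with $\T=\D_J$. For $\tau\in\Stab(\T)$ with heart $\B$, write $c_j(\tau)=c_j(\B)$. Consider the affine bundle
\[
\V_f:=\{(\tau,Z)\in\Stab(\T)\times V\mid Z|_{K(\T)}=Z_\tau\}
\]
over $\Stab(\T)$. At $(\tau,Z)$ we use the norm defined by the simple objects of $\A(\B)$. Let $U_f\subset\Stab(\D)$ be the set of $\sigma$ whose heart refines $f$ and whose simple objects outside $\T$ have charges in $\mathbb{H}$.

\begin{lem}\label{star}
The set $U_f$ is open, and restriction to $\T$ identifies it biholomorphically with the open subset of $\V_f$ on which $\Im Z(c_j(\tau))>0$ for all $j$. For $\epsilon>0$, the subset of $U_f$ on which these imaginary parts are all at least $\epsilon$ is closed in $\Stab(\D)$.
\end{lem}
\begin{proof}
Let $\sigma'$ be close to $\sigma$. By Lemmas \ref{steps} and \ref{near}, there are finitely many possibilities for its heart, and each is joined to the heart of $\sigma$ by simple tilts at objects with $\Im Z_\sigma=0$. Suppose that one of the two hearts refines $f$, and that $\Im Z_\sigma>0$ on its simple objects outside $\T$. Starting from that heart, we see inductively that each tilt is at an object of $\T$ and preserves the numbers $\Im Z_\sigma(c_j)$. So the other heart has the same properties. This proves both openness and closedness.

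By Lemma \ref{face}, restriction is a bijection onto the stated subset. It is continuous, because an object of $\T$ has the same Harder-Narasimhan filtration for $\sigma$ and for its restriction. It commutes with the local biholomorphisms to $V$, so it is an open embedding.
\end{proof}

The functions $Z(c_j(\tau))$ are $\Br_J$-invariant but discontinuous. We average them over rotations of $\tau$ alone:
\[
\zeta_j(\tau,Z):=\int_0^1Z\bigl(c_j(\theta\cdot\tau)\bigr)\,d\theta,\qquad \zeta=(\zeta_1,\dots,\zeta_m).
\]

\begin{prop}\label{average}
The map $\zeta$ is $\Br_J$-invariant and satisfies
\begin{equation}\label{close}
|\zeta_j-Z(c_j(\tau))|\le C\norm{Z_\tau}_\tau .
\end{equation}
The map $(\tau,\zeta)\colon\V_f\to\Stab(\T)\times\C^m$ is a bi-Lipschitz homeomorphism for the length metrics.
\end{prop}
\begin{proof}
Invariance is clear. If $\theta$ is not a phase of $\tau$, then $c_j(\theta\cdot\tau')$ is constant for $\tau'$ near $\tau$. So $\zeta$ is continuous by bounded convergence.

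Let $\phi_1<\dots<\phi_r$ be the phases of $\tau$ in $(0,1]$. By \eqref{jump}, when $\theta$ passes $\phi_k$, the class $c_j(\theta\cdot\tau)$ increases by a sum $\gamma_{jk}$ of classes of semistable objects of phase $\phi_k$. Hence
\begin{equation}\label{formula}
\zeta_j=Z(c_j(\tau))+\sum_kg\bigl(Z_\tau(\gamma_{jk})\bigr),\qquad g(z):=\Bigl(1-\frac{\arg z}{\pi}\Bigr)z .
\end{equation}
The function $g$ is Lipschitz on $\overline{\mathbb{H}}$, and we extend it to a Lipschitz function on $\C$. By equivariance and Theorem \ref{hearts} for $\T$, the number $r$ is bounded independently of $\tau$. So are the coordinates of $c_j(\B')-c_j(\B)$ in the basis $\Sim\B$, for all $\B'$ between $\B[-1]$ and $\B[1]$. This bounds the $\gamma_{jk}$ and gives \eqref{close}.

Near a point $\tau_0$, write
\begin{equation}\label{psi}
\zeta_j=Z(c_j(\tau_0))+\psi_j(\tau).
\end{equation}
By \eqref{formula}, at each point the continuous function $\psi_j$ agrees with one of finitely many functions of $Z_\tau$ which are $C$-Lipschitz for $\norm{\cdot}_{\tau_0}$. Here $C$ is independent of $\tau_0$. On a convex set, a continuous selection from finitely many $C$-Lipschitz functions is $C$-Lipschitz. The triangular form \eqref{psi} now shows that the bijection $(\tau,\zeta)$ and its inverse are locally Lipschitz with a uniform constant.
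\end{proof}

\section{Metric completions}
\subsection{The inductive statement}
We prove the following by induction on $n$. The proof ends in Section \ref{sec_construct}.

\begin{thm}\label{completion}
There is a homeomorphism $x\colon\overline{X}\to\h$ which restricts to a $W$-equivariant biholomorphism $X\to\h_{\reg}$ and has the following properties.
\begin{itemize}
\item[(1)] $x(\sigma)\to0$ if and only if $\norm{Z_\sigma}_\sigma\to0$.
\item[(2)] The norms of the constant vector fields of $\h$ lie in $L^p_{\mathrm{loc}}(\h)$ for all $p<\infty$.
\item[(3)] A small positive loop around the mirror of $\alpha$ has class $e_\alpha\in H_1(X;\Z)$.
\end{itemize}
If $Q$ is connected, then $x$ is $\C^*$-equivariant.
\end{thm}

For $n=1$, the function $\log Z(R_1)$ identifies $\Stab(\D)$ with $\C$, and $\Phi_1$ adds $\pi\bi(N-1)$ to it. So we can take $x=Z(R_1)^{1/(N-1)}$. For disconnected $Q$ we take products. We now assume that $Q$ is connected, that $n\ge2$, and that the theorem holds for fewer vertices.

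\subsection{Local models}
Let $f$ be a face with $\T=\D_J\ne\D$. By Proposition \ref{average} and the induction hypothesis, $(x(\tau),\zeta)$ identifies $\V_f/\PBr_J$ with $\h_{J,\reg}\times\C^m$, and its completion with $\h_J\times\C^m$. We correct $\zeta$ to make it holomorphic.

\begin{lem}\label{dbar}
There is a continuous map $u\colon\h_J\to\C^m$ such that $w:=\zeta-u(x)$ is holomorphic on $\V_f/\PBr_J$. The norms of the coordinate vector fields of $(x,w)$ lie in $L^p_{\mathrm{loc}}(\h_J\times\C^m)$ for all $p<\infty$. If $J=\{i\}$, we can choose $w$ so that
\begin{equation}\label{normal}
Z(R_i)=x^{N-1},\qquad Z(c_j(\tau_0))=w_j+\mu_jx^{N-1}\log x
\end{equation}
for a fixed $\tau_0$ and constants $\mu_j$.
\end{lem}
\begin{proof}
The local functions $\psi_j$ of \eqref{psi} differ by holomorphic functions. So the forms $\bar\partial\psi_j$ glue to a $\bar\partial$-closed $(0,1)$-form $\beta_j$ on $\h_{J,\reg}$. We have $|\beta_j(v)|\le C\norm{v}_\tau$ almost everywhere. Hence $\beta_j\in L^p_{\mathrm{loc}}(\h_J)$ for all $p<\infty$, by property (2).

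The mirrors have real codimension two. So they admit cut-off functions whose gradients tend to zero in $L^{p'}_{\mathrm{loc}}$ for $p'<2$. By H\"older's inequality, $\beta_j$ is $\bar\partial$-closed as a current on all of $\h_J$. Choose a distribution $u_j$ on $\h_J$ with $\bar\partial u_j=\beta_j$. By elliptic regularity, $u_j\in W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$, so $u_j$ is continuous. The function $w_j=\zeta_j-u_j$ is holomorphic by \eqref{psi}. The claim on norms follows from Proposition \ref{average}, property (2) and $d\zeta=dw+du$.

Let $J=\{i\}$. The monodromy around $x=0$ adds a multiple of $Z(R_i)$ to $Z(c_j(\tau_0))$. So $Z(c_j(\tau_0))-\mu_jx^{N-1}\log x$ is single valued for a suitable $\mu_j$. By \eqref{close}, it differs from $w_j$ by a holomorphic function of $x\neq0$ which is bounded near $0$. We absorb that function into $u_j$.
\end{proof}

\subsection{Charts}
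Let $\A$ be a heart. The parametrization of the stability conditions with heart $\A$ is Lipschitz, so it extends to a map $\pi_\A\colon\overline{\mathbb{H}}^n\to\overline{X}$.

\begin{prop}\label{chart}
Let $z\in(\mathbb{H}\cup\{0\})^n$ be nonzero. Assume that the simple objects with $z_i=0$ generate $\D_J$, and let $f$ be the resulting face of $\A$. Let $z'\in\mathbb{H}^m$ consist of the other coordinates. Then Lemma \ref{star} induces a homeomorphism from a neighborhood of the point $(x,\zeta)=(0,z')$ in $\h_J\times\C^m$ onto a neighborhood of $\pi_\A(z)$ in $\overline{X}$. Under it, $X$ corresponds to the complement of the mirrors.
\end{prop}
\begin{proof}
Choose $\epsilon>0$ with $\Im z'_j>2\epsilon$ for all $j$. Let $\Theta$ be a small open neighborhood of $q=(0,z')$, and let $\widetilde\Theta\subset\V_f$ be the preimage of its regular part $\Theta^\circ$. By \eqref{close} and property (1), we may assume that
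\[
\norm{Z_\tau}_\tau<\epsilon<\Im Z(c_j(\tau))\quad\text{on }\widetilde\Theta .
\]
Thus $\widetilde\Theta\subset U_f$. Every $\sigma\in\widetilde\Theta$ determines $f$, because $\T$ is generated by the simple objects of mass less than $\epsilon$. So if $b\in\PBr$ and $b\widetilde\Theta$ meets $\widetilde\Theta$, then $b$ fixes $f$, and $b\in\PBr_J$ by Lemma \ref{stabilizer}. Hence $\Theta^\circ\to X$ is an open embedding which preserves lengths.

Choose $r$ so that $\Theta$ contains the metric ball $B(q,5r)$. Consider a path in $X$ of length less than $3r$ which starts in $\Theta^\circ\cap B(q,r)$, and lift it to $\Stab(\D)$ with initial point in $\widetilde\Theta$. Suppose that it leaves $\widetilde\Theta$. Its first point outside $\widetilde\Theta$ still lies in $U_f$, by the closedness in Lemma \ref{star}. That point is within distance $4r$ of $q$, so it lies in $\widetilde\Theta$, a contradiction.

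It follows that $\Theta^\circ\cap B(q,r)\to X$ preserves distances, and that its image consists of all points of $X$ at distance less than $r$ from the image of $q$. Completing, we obtain an isometry between open balls. Finally, $q$ maps to $\pi_\A(z)$ by \eqref{close} and property (1).
\end{proof}

\begin{prop}\label{manifold}
The space $Y:=\overline{X}\setminus\{o\}$ is a connected complex manifold containing $X$, and $W$ and $\C^*$ act holomorphically on it. The action of $\C^*$ is proper, with compact quotient. Moreover,
\begin{equation}\label{radius}
C^{-1}\norm{Z_\sigma}_\sigma\le\operatorname{dist}(o,\sigma)\le C\norm{Z_\sigma}_\sigma .
\end{equation}
\end{prop}
\begin{proof}
Let $0\ne z\in\overline{\mathbb{H}}^n$, and let $Z$ be the corresponding charge on a heart $\A$. Choose $\theta\in[0,1]$ so that $e^{-\pi\bi\theta}Z$ takes no nonzero real value on $K(\D)$. Take stability conditions $\sigma_k$ with heart $\A$ whose charges tend to $Z$. After passing to a subsequence, the $\theta\cdot\sigma_k$ have a common heart. The limiting charges of its simple objects lie in $\mathbb{H}\cup\{0\}$. By Proposition \ref{parabolic}, $\pi_\A(z)$ is therefore a translate, under a rotation and an element of $W$, of the center of a chart in Proposition \ref{chart}. Such a center is moved by $\R_{>0}$, so $\pi_\A(z)\ne o$.

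There are finitely many hearts modulo $\PBr$. Homogeneity and the compactness of the unit sphere of $\overline{\mathbb{H}}^n$ now give \eqref{radius}. Consequently $\overline{X}$ is the union of the images of finitely many $\pi_\A$, and the unit sphere about $o$ is compact. This proves the claims on properness and compactness.

It also shows that the translates of our charts cover $Y$. We use the coordinates $(x,w)$ on them. The transition maps are continuous, and they are holomorphic off a hypersurface. So they are holomorphic by Riemann's extension theorem. The same argument applies to the group actions.
\end{proof}

\subsection{Boundary divisors}
By the charts and property (3), $Y\setminus X$ is a hypersurface, and a small positive loop around each of its components has class $e_\alpha$ for some $\alpha$. Let $H_\alpha$ be the union of the components with class $e_\alpha$. In a chart of Proposition \ref{chart}, $H_\alpha$ is the mirror of $\alpha$ if $\alpha$ is a root of $Q_J$, and is empty otherwise.

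Hence each $H_\alpha$ is smooth and $\C^*$-invariant. The $H_{\alpha_i}$ meet transversally, and no point lies on all $n$ of them. The first $n-1$ of them contain $\pi_{\H_0}(0,\dots,0,\bi)$.

\begin{prop}\label{chern}
The group $\C^*$ acts freely on $Y$, so $P:=Y/\C^*$ is a compact connected complex manifold. Let $\O(1)$ be the line bundle on $P$ of functions homogeneous of degree one, and let $\eta$ be its first Chern class. Then each divisor $H_\alpha/\C^*$ has class $\eta$, and $c_1(P)=n\eta$.
\end{prop}
\begin{proof}
Let $\omega_\alpha\in H^1(X;\Z)$ be the coefficient of $e_\alpha$. It vanishes on small loops around $H_\beta$ for $\beta\ne\alpha$, so it extends to $Y\setminus H_\alpha$. It takes the value $1$ on every orbit of the unit circle there. Thus no such orbit is constant or multiply covered. Stabilizers lie in the unit circle, and the sets $Y\setminus H_\alpha$ cover $Y$. Hence the action is free.

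Since $\omega_\alpha$ has degree one on the orbits, it is the class of a continuous function $Y\setminus H_\alpha\to\C^*$ which is homogeneous of degree one. This function trivializes $\O(1)$ off $H_\alpha/\C^*$, with winding number one around each component. So this divisor has class $\eta$.

The twists $\Phi_i$ all act on $K(\D)$ with the same determinant $\pm1$, and pure braids have even length. So $dZ(R_1)\wedge\dots\wedge dZ(R_n)$ is a nowhere vanishing holomorphic form on $X$. It is homogeneous of degree $nd/2$. By \eqref{normal}, it extends to $Y$ and vanishes to order exactly $N-2$ along each boundary component. Contracting with the generator of the $\C^*$-action, we get a section of $K_P\otimes\O(nd/2)$ with divisor $(N-2)\sum_\alpha H_\alpha/\C^*$. There are $nh/2$ positive roots, so
\[
c_1(K_P)=\Bigl((N-2)\frac{nh}{2}-\frac{nd}{2}\Bigr)\eta=-n\eta.\qedhere
\]
\end{proof}

\section{From stability conditions to periods}
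\subsection{A characterization of projective spaces}
\begin{lem}\label{projective}
Let $P$ be a compact connected complex manifold of dimension $l\ge1$ with $c_1(P)=(l+1)\eta$. Suppose that there are $l$ smooth hypersurfaces $D_1,\dots,D_l$ of class $\eta$, possibly disconnected, which meet transversally and have a common point. Then $P\cong\P^l$, and $\eta$ is the hyperplane class.
\end{lem}
\begin{proof}
If $l=1$, then $2-2g(P)=2\deg\eta>0$, and the claim follows. Let $l\ge2$, and let $S$ be the component of $D_1$ through a common point. By adjunction and induction, $S\cong\P^{l-1}$ with normal bundle $\O_S(1)$. Consider
\[
0\to\O_P((k-1)S)\to\O_P(kS)\to\O_S(k)\to0\qquad(k\ge1).
\]
As $H^1(\O_S(k))=0$, the numbers $h^1(\O_P(kS))$ are non-increasing, and so they are eventually constant. Thus all sections of $\O_S(k)$ lift to $P$ for large $k$. It follows that $\O_P(S)$ is big and that $P$ is Moishezon.

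A nonzero holomorphic $1$-form vanishing to order $k\ge0$ along $S$ would give a nonzero section of $\Omega^1_P|_S(-k)$. This bundle is an extension of $\Omega^1_S(-k)$ by $\O_S(-k-1)$, so it has no such section. Hodge symmetry holds on Moishezon manifolds, and hence $H^1(\O_P)=0$.

The sequence for $k=1$ now shows that $|S|$ defines a morphism $\varphi\colon P\to\P^l$, which is a local isomorphism along $S$. Its ramification divisor $R$ satisfies $K_P=-(l+1)S+R$. So the effective divisor $R+(l+1)(D_1-S)$ has class zero. It must vanish, as we see by pulling back to a projective modification of $P$. Thus $D_1=S$, and $\varphi$ is unramified and hence an isomorphism.
\end{proof}

\subsection{Construction of isomorphisms}\label{sec_construct}
\begin{proof}[Proof of Theorem \ref{completion}]
By Proposition \ref{chern} and Lemma \ref{projective}, $P\cong\P^{n-1}$ and $\O(1)$ is the hyperplane bundle. So there is a $\C^*$-equivariant biholomorphism $Y\cong\C^n\setminus\{0\}$. By homogeneity, it extends to a homeomorphism $\overline{X}\cong\C^n$. The $H_\alpha$ become hyperplanes, and $H_{\alpha_1},\dots,H_{\alpha_n}$ are independent.

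The action of $W$ is holomorphic and commutes with scalars, so it is linear. In a chart with $J=\{i\}$, the element $r_{\alpha_i}$ acts by $(x,\zeta)\mapsto(-x,\zeta)$. So it is a reflection $v\mapsto v-\ell_i(v)v_i$ with mirror $H_{\alpha_i}$. The Coxeter relations give $\ell_i(v_j)=0$ for distinct non-adjacent vertices, and $\ell_i(v_j)\ell_j(v_i)=1$ for adjacent ones. As the Dynkin diagram is a tree, we can rescale the pairs $(\ell_i,v_i)$ so that $(\ell_i(v_j))$ is the Cartan matrix. This identifies $\C^n$ with $\h$ as a representation of $W$, and $H_\alpha$ with the mirror of $\alpha$.

Property (3) holds by the definition of $H_\alpha$, and (1) follows from \eqref{radius}. Property (2) holds away from the origin by Lemma \ref{dbar} and \eqref{compare}. It holds at the origin because the norms in question are homogeneous of degree $d/2-1\ge0$ under $\R_{>0}$.
\end{proof}

Since $\Stab(\D)$ is simply connected, $x$ makes it the universal cover of $M_{\reg}$. It remains to identify the central charges and the deck transformations. We keep assuming that $Q$ is connected.

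\subsection{Central charges}
\begin{prop}\label{periods}
The functions $Z(R_1),\dots,Z(R_n)$ form a basis of the twisted periods.
\end{prop}
\begin{proof}
Let $\nabla$ be the connection on the cotangent bundle of $X=\h_{\reg}$ for which the $dZ(R_i)$ are flat. It is invariant under $W$ and $\C^*$. Near a general point of the mirror of $\alpha$, formula \eqref{normal} gives
\[
\nabla dx=-(N-2)\frac{dx}{x}\otimes dx,\qquad\nabla dw_j=-(N-1)\mu_jx^{N-3}dx\otimes dx .
\]
So $\nabla$ has a logarithmic pole, whose residue is $-2\nu$ times a projection onto the conormal line. The residue commutes with $r_\alpha$, so it equals $-\nu(1-r_\alpha)$.

Hence $\nabla-\nabla^\nu$ is holomorphic outside codimension two, and therefore on $\h$. By $\C^*$-invariance, its coefficients are homogeneous of degree $-1$, so they vanish. Central charges have degree $d/2$, and the result follows.
\end{proof}

\subsection{Deck transformations}
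\begin{prop}\label{generators}
For a suitable base point, $\Phi_1,\dots,\Phi_n$ act as the standard generators of $\pi_1(M_{\reg})$.
\end{prop}
\begin{proof}
We locate a real chamber by means of a duality. The opposite algebra of $\Gamma_NQ$ is obtained, up to signs in the differential, by exchanging the degrees of $a$ and $a^*$. As $Q$ is a tree, this change is undone by shifting the indecomposable projective modules and rescaling the generators. Linear duality thus gives an exact anti-autoequivalence $\Du$ of $\D$ with $\Du R_i=R_i[m_i]$ for some $m_i\in\Z$.

Define $\sigma^\dagger$ by $\sli^\dagger(\phi)=\Du\sli(-\phi)$ and $Z^\dagger(\Du E)=\overline{Z(E)}$. Then $(\Phi_i\sigma)^\dagger=\Phi_i^{-1}\sigma^\dagger$. So $\dagger$ induces an antiholomorphic automorphism of $X$. It commutes with $W$ and satisfies $(\lambda x)^\dagger=\bar\lambda x^\dagger$. It is Lipschitz by \eqref{compare}, so it extends to an antilinear map of $\h$. By Schur's lemma, this map is a multiple of complex conjugation.

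Choose integers $l_i$ such that $\phi_i:=l_i-m_i/2\in\{1/2,1\}$, and put $S_i=R_i[l_i]$. For adjacent $i,j$, let $k_{ij}$ be the degree of $\Hom^\bullet(R_i,R_j)$. Applying $\Du$ gives $k_{ij}+m_i-m_j=k_{ji}=N-k_{ij}$. So $\Hom^\bullet(S_i,S_j)$ lies in degree $N/2+\phi_i-\phi_j\ge1$. Hence the $S_i$ are the simple objects of a heart. For $\rho\in\R_{>0}^n$, let $\sigma_\rho$ have this heart and $Z(S_i)=\rho_ie^{\pi\bi\phi_i}$. Then $\sigma_\rho^\dagger=\sigma_\rho$.

Since $\dagger$ has nonzero fixed points, it becomes complex conjugation after we rescale $x$. The $\sigma_\rho$ then map into one real chamber. As $\rho_i\to0$, they tend to a general point of $H_{\alpha_i}$. So the walls of the chamber are the simple mirrors, and after a change of sign it is the fundamental chamber. In the chart at that point of $H_{\alpha_i}$, a positive half-turn of the coordinate $x$, with $\zeta$ fixed, leads from $\sigma_\rho$ to $\Phi_i\sigma_\rho$. This is the path of Section \ref{sec_braid}.
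\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{completion} and Proposition \ref{generators} give a biholomorphism $K_N$ which is equivariant for $\Br$ and $\C$. By Propositions \ref{known}(1) and \ref{periods}, taking periods defines a $\Br$-equivariant map $\Lambda_N\to K(\D)\otimes\C$.

Let $\delta\in\Lambda_N$ be the vanishing cycle at the first wall. Its period is not identically zero, by the local form of a Morse singularity. For $n\ge2$, the image of $\Phi_1-1$ on $\Lambda_N\otimes\C$ is $\C\delta$ by the Picard-Lefschetz formula, and its image on $K(\D)\otimes\C$ is $\C[R_1]$. So $\delta$ maps to $\mu[R_1]$ with $\mu\ne0$. This is also clear for $n=1$.

The $\Br$-orbits of $\delta$ and $[R_1]$ span the lattices $\Lambda_N$ and $K(\D)$, both of rank $n$. Hence $\Lambda_N$ maps isomorphically onto $\mu K(\D)$. Composing $K_N$ with the action of a suitable $a\in\C$, we make $\mu=1$.
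\end{proof}

\section{The case $N=\infty$}\label{sec_infty}
\subsection{Rescaled isomorphisms}
A compact subset of $\Stab(\D^\infty_Q)$ involves finitely many hearts $\A$. For large $N$, formula \eqref{imm} shows that $L$ is bijective on $\Hom^k$, $k\le1$, between objects of each such $\A$. So $L\A$ is the extension closure of the images of the simple objects. These generate $\D^N_Q$, so $L\A$ is a heart, equivalent to $\A$.

We put $j_N(Z,\A):=(Z,L\A)$. This stability condition has slicing $L\sli(\phi)$. Hence $j_N$ is continuous, and it is a local biholomorphism preserving central charges. Each statement below is made on a given compact set and for large $N$.

By \cite{KST}, there is $\sigma_G\in\Stab(\D^\infty_Q)$ with $\Se\sigma_G=(1-2/h)\cdot\sigma_G$. Lemma \ref{coxeter} gives $c\,j_N\sigma_G=(-d/h)\cdot j_N\sigma_G$. Put $x_N:=x\circ j_N$. Then $x_N(\sigma_G)$ is an eigenvector of an element of $W$ with eigenvalue $e^{2\pi\bi/h}$, so $t^2,\dots,t^n$ vanish there. We rescale $x$ so that $t(x_N(\sigma_G))=(1,0,\dots,0)$.

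We magnify a neighborhood of this point by the coordinates $s$ defined by
\[
t^1=1+s^1/\nu,\qquad t^i=\nu^{-q_i}s^i\quad(i>1).
\]
We regard $s$ as a point of $M$. After rescaling $\xi$, we have $F(\cdot,t)=1+F(\cdot,s)/\nu$. So the contractible set $B_\nu:=\{|s|<\nu\}$ maps into $M_{\reg}$. The equations of Proposition \ref{known}(2) become
\begin{equation}\label{scaled}
\partial_i\partial_jp=dp\bigl(G_\nu((e+\Eu/\nu)^{-1}\circ\partial_i\circ\partial_j)\bigr),\qquad
(\nu e+\Eu)p=(\nu+1/h)p,
\end{equation}
where $G_\nu:=G/\nu$ tends to the identity. Let $s_N$ be the map $x_N$ written in the coordinates $s$. Then $s_N(\sigma_G)=0$.

\subsection{An a priori estimate}
We use a standard iteration argument.

\begin{lem}\label{iterate}
Let $m\colon[0,1)\to\R_{\ge0}$ be bounded, and let $a,b\ge0$. If $m(r)\le a+b\,m(r')^{1/2}/(r'-r)$ for all $r<r'$, then $m(1/2)\le2a+64b^2$.
\end{lem}
\begin{proof}
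For $r_k=1-2^{-k}$ we get $m(r_k)\le a+2b^24^{k+1}+m(r_{k+1})/8$. Iterate from $k=1$.
\end{proof}

\begin{prop}\label{bounded}
The maps $s_N$ are uniformly bounded on compact sets.
\end{prop}
\begin{proof}
We work along holomorphic maps from the closed unit disk to a fixed compact subset of $\Stab(\D^\infty_Q)$, on which $Z$ is an affine function of the parameter $z$. By Proposition \ref{periods}, all twisted periods are affine in $z$ as well.

First we bound $x_N$. For adjacent $i,j$, the function $\alpha_i(x_N)/\alpha_j(x_N)$ omits $0$, $-1$ and $\infty$. It has finitely many possible values at $\sigma_G$. By the theorems of Montel and Hurwitz, $y:=x_N/\alpha_1(x_N)$ stays in a compact subset of $\h_{\reg}$, with bounded derivatives.

Along a disk we have $x_N''+\nu\,x_N'\star x_N'=0$. Put $\varphi=(\log\alpha_1(x_N))'$. Applying $\alpha_1$ and using $y\star v=hv$, we obtain
\[
\varphi'+(1+\nu h)\varphi^2+\nu\,\alpha_1(y'\star y')=0,
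\]
where $\star$ is taken at $y$. So $|\varphi|\le C+|\varphi'|^{1/2}$. By Cauchy's estimate and Lemma \ref{iterate}, $\varphi$ is bounded on $|z|\le1/2$ independently of $N$. Hence $x_N$ is uniformly bounded on compact sets.

Now let $\gamma(z)$ be the restriction of $s_N$ to a disk, and put $m(r)=\max_{|z|\le r}|\gamma(z)|$. By \eqref{scaled},
\begin{equation}\label{geodesic}
\gamma'\circ\gamma'=-(e+\Eu/\nu)\circ G_\nu^{-1}\gamma'' .
\end{equation}
Off a finite set of $z$, the critical points $\xi(z)$ and critical values $u(z)$ of $F(\cdot,\gamma(z))$ are locally holomorphic. Evaluation at $\xi(z)$ is a character $\chi$ of the Jacobi ring, with $\chi(\Eu)=u$ and $\chi(\gamma')=u'$. The number $1+u/\nu$ is a critical value of $F(\cdot,t(x_N))$, so it is bounded by the first step. Apply $\chi$ to \eqref{geodesic}, and use \eqref{size} and Cauchy's estimate. For $|z|\le r<r'$, this gives
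\[
|u'|^2\le C\sum_im(r')^{1-q_i}\,\frac{m(r')^{q_i}}{(r'-r)^2}\le\frac{C\,m(r')}{(r'-r)^2}.
\]
Integrating along rays, we find $m(r)\le|\gamma(0)|+C\,m(r')^{1/2}/(r'-r)$. Lemma \ref{iterate} yields $m(1/2)\le2|\gamma(0)|+C$. As $\Stab(\D^\infty_Q)$ is connected, finite chains of disks carry the bound from $\sigma_G$ to any compact set.
\end{proof}

\subsection{Passage to the limit}
By Proposition \ref{bounded}, a subsequence of $s_N$ converges to a holomorphic map $s_\infty\colon\Stab(\D^\infty_Q)\to M$. From now on, $N$ runs through this subsequence.

Let $\Pi_\nu\colon B_\nu\to\C^n$ be the vector of solutions of \eqref{scaled} with $d\Pi_\nu(0)=\mathrm{id}$. The coefficients of this linear system converge locally uniformly on $M$. So $\Pi_\nu$ converges to a local biholomorphism $\Pi_\infty\colon M\to\C^n$.

Lift $B_\nu$ to $\Stab(\D^N_Q)$ through $j_N\sigma_G$. By Proposition \ref{periods}, on this lift we have $\Pi_\nu=A_NZ$, where $A_N$ is the linear map $ds_N(\sigma_G)\colon V\to\C^n$. Putting $A=\lim A_N$, we obtain
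\begin{equation}\label{limit}
\Pi_\infty\circ s_\infty=A\circ\mathcal{Z}.
\end{equation}

We say that $v\in V$ is \emph{degenerating} at $\sigma\in\Stab(\D^\infty_Q)$ if there is $\theta\in\R$ with the following property. The charge $e^{-\pi\bi\theta}(Z_\sigma+\rho v)$ sends all simple objects of the heart of $\theta\cdot\sigma$ into $\mathbb{H}$ for $0\le\rho<1$, and it sends one of them to $0$ for $\rho=1$.

\begin{lem}\label{degenerate}
For each compact set $K\subset M$, there is $r>0$ such that $|Av|\ge r$ whenever $s_\infty(\sigma)\in K$ and $v$ is degenerating at $\sigma$.
\end{lem}
\begin{proof}
Choose $r$ so that, for large $\nu$ and all $s$ near $K$, the local inverse of $\Pi_\nu$ at $s$ exists on the ball of radius $r$ about $\Pi_\nu(s)$. Suppose that $|Av|<r$. Then for large $N$, the whole segment $Z_\sigma+\rho v$, $0\le\rho\le1$, lifts to a path in $\Stab(\D^N_Q)$ starting at $j_N\sigma$. By uniqueness of lifts, its rotation by $\theta$ has a constant heart for $\rho<1$. The mass of a simple object of that heart tends to zero as $\rho\to1$. This contradicts the continuity of masses at the end point.
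\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
First, $A$ is invertible. Otherwise, take $v\ne0$ with $Av=0$. Rescale it so that $v(R_i)=-\epsilon\bi$ for some $i$ and some $\epsilon>0$, and $|v(R_j)|<1$ for all $j$. Let $\sigma$ have the standard heart, with $Z(R_i)=\epsilon\bi$ and $Z(R_j)=\bi$ for $j\ne i$. Then $v$ is degenerating at $\sigma$, contrary to Lemma \ref{degenerate}. By \eqref{limit}, $s_\infty$ is therefore a local biholomorphism.

Next, suppose that $\sigma$ has a stable object $S$ of mass $\epsilon$. After a rotation, $S$ is simple in the heart and all simple objects have charges in $\mathbb{H}$. Define $v$ by $v(S)=-Z_\sigma(S)$ and $v=0$ on the other simple objects. Then $v$ is degenerating. The classes of the simple objects form a basis consisting of roots, and there are finitely many such bases. So $|Av|\le C\epsilon$. By Lemma \ref{degenerate}, the masses of stable objects are bounded below on $s_\infty^{-1}(K)$ for each compact $K$.

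The classes of stable objects are roots, so the support property holds on $s_\infty^{-1}(K)$ with a uniform constant. By the deformation theorem \cite{Br1,Ba}, at each point of this set $\mathcal{Z}$ has a local inverse on a ball of uniform radius. Together with \eqref{limit}, this shows that $s_\infty$ has the path lifting property. Thus it is a connected covering of $M\cong\C^n$, and hence a biholomorphism. Let $K_\infty$ be its inverse.

It remains to compare the lattices. Work on a small open set of $s$ where the critical values $u_1,\dots,u_n$ have distinct imaginary parts. For large $\nu$, let $\gamma_j^\nu\subset\C^3$ be the thimble over the segment from $u_j$ to $-\nu$. The $N$-spheres fibered over these thimbles form a basis of $\Lambda_N$. Integration along the fibers shows that their periods are, up to signs and a common constant,
\[
p_j^\nu(s)=\int_{\gamma_j^\nu}\bigl(1+F(\xi,s)/\nu\bigr)^{\nu-1}d\xi .
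\]
On $\gamma_j^\nu$ we have $1+F/\nu=(1+u_j/\nu)(1-\rho/\nu)$ with $0\le\rho\le\nu$, and the fiber integrals of $d\xi/dF$ grow at most polynomially in $\rho$. By dominated convergence, the $p_j^\nu$ tend to the oscillatory integrals $p_j$ over a basis of $\Lambda_\infty$.

By Theorem \ref{main}, on $B_\nu$ the vector $(Z(R_i))_i$ equals $\mu_Ng_N(p_j^\nu)_j$ for some $\mu_N\in\C^*$ and $g_N\in\mathrm{GL}(n,\Z)$. This vector is $A_N^{-1}\Pi_\nu$, which tends to $A^{-1}\Pi_\infty=\mathcal{Z}\circ K_\infty$. By Proposition \ref{known}(3), $\mu_Ng_N$ tends to an invertible matrix. Taking determinants, we see that $|\mu_N|$ has a nonzero limit, and so $g_N$ is bounded. Along a subsequence, $g_N=g$ is constant and $\mu_N\to\mu\ne0$. Thus $\mathcal{Z}\circ K_\infty=\mu\,g\,(p_j)_j$. We use $g$ to identify the lattices, and remove $\mu$ by the action of $\C$.
\end{proof}

\end{document}
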